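# Emergence of undercompressive shock waves from large step-like data, uniformly in the zero diffusion limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a non-convex conservation law regularized by diffusion and positive dispersion. For the cubic flux and end states of opposite signs, traveling wave analysis predicts an undercompressive shock when diffusion is small, and modulation theory predicts a kink when it is absent. We prove that these waves emerge from the initial value problem. For every smooth step-like datum, however large, and all sufficiently small diffusion, the solution converges exponentially to the undercompressive profile on a region that includes a linearly widening part of the intermediate state. All constants are uniform down to zero diffusion, and the asymptotic phase is explicit for the cubic flux. Thus the long-time and zero diffusion limits commute at this wave. The convergence also holds for non-cubic fluxes whose deviation from the cubic is compactly supported and at most a small multiple of the diffusion. The proof uses a spectral maximum principle: the bottom of the spectrum of a suitably shifted Miura operator cannot decrease.

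## 1. Introduction

When the flux of a scalar conservation law is non-convex, its shock waves depend on the small-scale physics that regularizes them. The standard model of this dependence is

$$u_t+f(u)_x=\nu u_{xx}+\mu u_{xxx},\qquad \nu\ge0,\quad \mu>0. \tag{1.1}$$

For $f(u)=u^3$ this is the modified KdV–Burgers (mKdVB) equation, which reduces to the defocusing mKdV equation at $\nu=0$.

El, Hoefer and Shearer [6] compared the Riemann problems for these two equations. Suppose the end states satisfy $u_->0>u_+$. For small $\delta=\nu/\sqrt\mu>0$, their classification gives an undercompressive shock and a faster Lax shock or rarefaction ($\Sigma|$S or $\Sigma|$R). For $\nu=0$ it gives a kink and a faster dispersive shock wave (DSW) or rarefaction (K$|$DSW or K$|$R). A central conclusion of [6] is that the kink is the zero diffusion limit of the undercompressive shock.

That conclusion rests on traveling wave profiles, modulation theory and simulations. The aim of this paper is to establish it for solutions of the initial value problem, uniformly in time, and to extend it beyond the cubic flux.

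### 1.1. Undercompressive shocks

The undercompressive profiles of the mKdVB equation were found by Jacobs, McKinney and Shearer [10]. General concave–convex fluxes are treated in [2], and the associated kinetic relations in [8]. Dodd [5] proved spectral stability for small diffusion. Together with the theory of Howard and Zumbrun [9], this gives asymptotic stability of a single profile under small perturbations, at fixed $\nu>0$.

Large perturbations have been treated for the convex KdV–Burgers equation when dispersion is limited relative to diffusion [1, 4]. For the cubic flux with the opposite sign of dispersion, Eun, Han and Kim [7] recently proved stability of shock-rarefactions under small perturbations, for weak dispersion. These results do not cover the formation of an undercompressive wave together with a second large wave, and their estimates do not extend to $\nu=0$.

### 1.2. Kinks and DSWs

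The modulation description of the purely dispersive problem is given in [6, 11]. Merle and Vega [15] and Buckmaster and Koch [3] studied stability of the mKdV kink in connection with the Miura map [16]. Asymptotic stability of kinks for generalized KdV equations is considered in [21]. Riemann–Hilbert methods give detailed asymptotics for kink-type and step-like data [18, 19, 20], but require $\nu=0$ and an exactly cubic flux. Perturbation theory [17] predicts that a weakly perturbed kink develops a shelf in front of it.

The obstacle to a uniform theory is the second wave. It generates oscillations whose energy grows with time, and diffusion gives no uniform control of them. We must show that they never return to the undercompressive wave.

### 1.3. Overview of this work

In §2 we describe the traveling waves and state the main theorem. Section 3 proves the spectral maximum principle. In §4 it is used to obtain exponential decay of an energy whose weight is built from the solution. Section 5 converts this decay into convergence, and §6 compares the result with the zero diffusion mapping and time scales of [6]. The appendices treat the profiles and the Cauchy problem.

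Several ingredients have established origins. Monotone weights for KdV-type equations go back to Kato [12] and Martel and Merle [14]. The use of the Miura variable near a kink follows [15, 3]. The logarithmic derivative of our weight involves the reciprocal of a diagonal Green's function, the conserved density exploited by Killip and Vişan [13]. To our knowledge, the spectral monotonicity and the uniform large-data estimate are new.

## 2. Non-classical shocks and step-like data

Rescaling $x$ and $t$ by $\sqrt{2\mu}$ puts (1.1) in the form

$$u_t+f(u)_x=\gamma u_{xx}+\tfrac12u_{xxx},\qquad \gamma=\delta/\sqrt2. \tag{2.1}$$

We take

$$f(u)=u^3+g(u),\qquad g\in C^\infty,\quad \operatorname{supp}g\subset[-L,L],$$

with $L$ arbitrary but fixed. We write $\|g\|$ for the $C^5$ norm and $a=u_->0$ for the left state.

### 2.1. Traveling wave solutions

For small $\gamma$ and $\|g\|$, there is a decreasing traveling wave $\varphi(x-st)$ from $a$ to a state $b<0$. When $g=0$ it is [10]

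$$\varphi(x)=\frac\gamma3-a_\gamma\tanh(a_\gamma x),\qquad a_\gamma=a-\frac\gamma3,\qquad b=-a+\frac{2\gamma}3,\qquad s=a_\gamma^2+\frac{\gamma^2}3. \tag{2.2}$$

In general $b$ and $s$ differ from these values by $O(\|g\|)$. In particular $s<f'(a)$ and $s<f'(b)$, so the wave is undercompressive.

Appendix A constructs the profile as a solution of $\varphi'=G(\varphi)$. The function $G\in C^3(\mathbb R)$ is negative on $(b,a)$ and positive outside $[b,a]$. It differs from $(u-a)(u-b)$ by a compactly supported function of $C^2$ norm $O(\|g\|)$. With

$$\tilde f(u)=f(u)-f(a)-s(u-a),\qquad R=\tfrac12GG'+\gamma G-\tilde f,$$

we have

$$R=0\ \text{ near }[b,a],\qquad |R'(u)|\le C\|g\|(1+|u|). \tag{2.3}$$

### 2.2. The Riemann problem

We call $u_0$ *step-like* if it is smooth, equals $a$ for $x\ll0$, and equals a constant $u_+<0$ for $x\gg0$. It may have any amplitude and any number of sign changes. The corresponding solution is smooth and global (Appendix B).

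For bounded $v$, define

$$\Lambda(v)=\inf\{\|\psi_x+v\psi\|_2:\ \psi\in H^1(\mathbb R),\ \|\psi\|_2=1\}.$$

This quantity is 1-Lipschitz in $v$ for the supremum norm. Its square is the bottom of the spectrum of $-\partial_x^2+v^2-v_x$.

Every step-like datum has $\Lambda(u_0)>0$. Indeed, the essential spectrum begins at $\min(a^2,u_+^2)$, and the only candidate for a zero mode, $\exp(-\int u_0)$, is not square integrable.

Finally, set $y_-=a+2\gamma/3$ and

$$Z[u](x)=\exp\Big(2y_-x+2\int_{-\infty}^x(u-a)\,dx'\Big),\qquad I[u]=\int_{\mathbb R} Z[u]\,dx .$$

**Theorem 1.** *Given $a,\lambda,L>0$, there are $\gamma_0,\theta,\kappa,c>0$ with the following property. For every step-like $u_0$ with $\Lambda(u_0)\ge\lambda$, there are $C,T$ such that, whenever*

$$0\le\gamma\le\gamma_0,\qquad \|g\|\le\theta\gamma,$$

*the solution of (2.1) satisfies*

$$\|u(\cdot+st,t)-\varphi(\cdot-x_\infty)\|_{H^1(-\infty,\kappa t)}\le Ce^{-ct},\qquad t\ge T, \tag{2.4}$$

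*for a constant $x_\infty$ with*

$$\Big|x_\infty-\frac1{2y_-}\log\frac{I[u_0]}{I[\varphi]}\Big|\le C\|g\|. \tag{2.5}$$

The constants $C,T,\kappa,c$ do not depend on $\gamma$ or $g$. The data range over the whole quadrant $u_->0>u_+$, and the opposite quadrant follows by the reflection $u\to-u$.

## 3. A spectral maximum principle

Equation (2.1) has no pointwise maximum principle. The following result takes its place.

**Theorem 2.** *Let $u$ solve (2.1) with step-like data, and put $v=u-2\gamma/3$. If $g=0$, then $\Lambda(v(\cdot,t))$ is nondecreasing for every $\gamma\ge0$. The same holds for general $g$ if $\gamma\le1$, $\Lambda(v(\cdot,0))\ge\lambda_0>0$ and $\|g\|_{C^2}\le\theta\gamma$, where $\theta=\theta(\lambda_0,L)>0$.*

*Proof.* Let $E=\Lambda(v)^2$, which is continuous in $t$. Consider a time at which $E$ lies below the essential spectrum. Then $E$ is a simple eigenvalue, differentiable in $t$, with a positive normalized eigenfunction $\psi$. Put $\chi=\psi_x+v\psi$, so that $\chi_x=v\chi-E\psi$. The functions $B=\chi^2-E\psi^2$ and $S=\chi^2+E\psi^2$ satisfy

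$$(\psi\chi)_x=B,\qquad B_x=2vS-4E\psi\chi,\qquad S_x=2vB. \tag{3.1}$$

Write $\tilde g(v)=g(v+2\gamma/3)$. First-order perturbation theory and (2.1) give

$$E'=2\int\psi\chi\,v_t=-2\int B\Big[\tfrac12v_{xx}-v^3-\tfrac43\gamma^2v+\gamma(v_x-2v^2)-\tilde g(v)\Big].$$

By (3.1), $\int Bv=0$ and

$$\tfrac12\int Bv_{xx}=-\int v_x(vS-2E\psi\chi)=\int Bv^3 .$$

The first three terms therefore contribute nothing, which is the isospectrality of mKdV. In terms of $z=\chi/\psi$, one more use of (3.1) gives

$$E'=2\int\psi^2\big[\gamma(4v^2z^2-4Evz)+(z^2-E)\tilde g(v)\big]. \tag{3.2}$$

The function $z$ solves $z_x=2vz-z^2-E$ on the whole line, which forces $|z|\le2\|v\|_\infty$. For smooth $H$,

$$(\psi^2H(z))_x=\psi^2\big[H'(z)z_x+2(z-v)H(z)\big], \tag{3.3}$$

and this has integral zero. We make two choices of $H$.

For $H=z^3+Ez$, the bracket in (3.3) equals $4vz^3-(z^2+E)^2$. Subtracting it from $4v^2z^2-4Evz$ leaves $z_x^2$.

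For the term containing $\tilde g$, let $\zeta=(z^2+E)/(2z)$, so that $z_x=2z(v-\zeta)$. The function $H=z\tilde g(\zeta)$ is smooth, because it vanishes near $z=0$. Its bracket is $(z^2-E)[\tilde g(\zeta)+\tilde g'(\zeta)(v-\zeta)]$. Hence

$$E'=2\int\psi^2\big[\gamma z_x^2+(z^2-E)\Delta\big],\qquad \Delta=\tilde g(v)-\tilde g(\zeta)-\tilde g'(\zeta)(v-\zeta), \tag{3.4}$$

with $\Delta=\tilde g(v)$ at $z=0$. For $g=0$ this gives $E'\ge0$.

For general $g$, let $L_1=L+1$, so that $\tilde g$ is supported in $[-L_1,L_1]$. If $|z|\ge E/(4L_1)$, Taylor's theorem gives

$$|(z^2-E)\Delta|\le\tfrac18\big(1+16L_1^2/E\big)\|g''\|_\infty z_x^2 .$$

If $|z|<E/(4L_1)$, then $|\zeta|>2L_1$ and $\Delta=\tilde g(v)$. This vanishes unless $|v|\le L_1$, in which case $|z_x|\ge(z^2+E)/2$. Thus

$$|(z^2-E)\Delta|\le4E^{-1}\|g\|_\infty z_x^2 .$$

For small $\theta$, it follows that $E'\ge0$ whenever $E\ge\lambda_0^2/2$ and $E$ is below the essential spectrum. The bottom of the essential spectrum is constant in time and bounds $E$ from above. By continuity, $E$ is nondecreasing. $\square$

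## 4. Decay of a weighted energy

From now on we work in the frame moving with speed $s$, under the hypotheses of Theorem 1 with $\theta\le1$. In this section $C$ and the constants in $O(\cdot)$ depend only on $a$ and $L$.

Define

$$y=u+\tfrac23\gamma,\qquad P=G(u)-u_x,\qquad Y=P_x+G'(u)P .$$

The quantity $P$ vanishes on every translate of $\varphi$. Equation (2.1) becomes

$$u_t=Q_x,\qquad Q=\tfrac12u_{xx}+\gamma u_x-\tilde f(u)=-\tfrac12Y-\gamma P+R(u). \tag{4.1}$$

We will repeatedly use

$$G=y^2-a^2+O(\gamma)(1+|y|),\qquad G'=2y+O(\gamma). \tag{4.2}$$

If $\gamma_0\le\min(1,\lambda/4)$, then Theorem 2 with $\lambda_0=\lambda/2$ and the Lipschitz property of $\Lambda$ give

$$\Lambda(y(\cdot,t))\ge\lambda-2\gamma\ge\lambda/2\qquad(t\ge0). \tag{4.3}$$

### 4.1. The weight

The Hopf–Cole-type density $Z=Z[u]$ satisfies $Z_x=2yZ$ and $Z_t=2QZ$. It decays exponentially at both ends, since $|u_+|\ge\lambda$. Let

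$$V=(u-\gamma/3)^2+\gamma^2/3-s-u_x=P+O(\gamma)(1+|y|).$$

With $u_*=-2\gamma/3$, we have $y[(u-\gamma/3)^2+\gamma^2/3]=u^3-u_*^3$. Direct differentiation then gives

$$Z_t+(VZ)_x=\sigma(u)Z,\qquad \sigma(u)=-2\big[\tilde f(u_*)+g(u)-g(u_*)\big]. \tag{4.4}$$

For $g=0$, $u_*$ is the third zero of $\tilde f$, so (4.4) is an exact conservation law. In general $|\sigma|+|\sigma'|\le C\|g\|$.

Introduce

$$M=\int_{-\infty}^xZ,\qquad N=\int_x^\infty Z,\qquad \Theta=\frac NM,\qquad r_L=\frac Z{2M},\qquad r_R=\frac Z{2N},$$

and put $r=r_L+r_R$, $d=r_R-r_L$ and $m=-y-d$. Then

$$(r_L)_x=2r_L(y-r_L),\qquad (r_R)_x=2r_R(y+r_R), \tag{4.5}$$

so that

$$r_x=-2mr,\qquad d_x=m^2+r^2-y^2,\qquad |y|\le|m|+r. \tag{4.6}$$

By (4.4),

$$(\log\Theta)_x=-2r,\qquad (\log\Theta)_t=2rV+O(\gamma). \tag{4.7}$$

For small constants $\alpha,\beta>0$, we choose the weight

$$w=\Theta^\alpha e^{-2\beta x},\qquad w_x=-2hw,\qquad h=\alpha r+\beta .$$

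Let $\Phi=\int wP^2$ and $D_j=\int w\mathcal D_j$, where

$$\mathcal D_0=P_x^2+y^2(P^2+G_+^2),\qquad \mathcal D_1=r\big[P_x^2+(1+m^2+r^2)P^2\big],$$

and $G_+=\max(G,0)$.

At each time, (4.5) bounds $r_L$ and $r_R$ by $\|y\|_\infty$. The weight decays exponentially on the right. On the left, $u-a$ and its derivatives decay faster than any exponential (Appendix B). These facts justify the integrations by parts below. No bound on $u$ that is uniform in time is used.

### 4.2. The energy identity

Since $P_t=G'Q_x-Q_{xx}$, we have $\int wPP_t=\int w(Y-2hP)Q_x$. Insert (4.1), integrate the terms containing $Y_x$ by parts, and use (4.6) and (4.7). With $q=\frac12Y^2+YP_x$, the result is

$$\tfrac12\Phi'=-\alpha\int wr\,(q-P^3-2mPY)-\beta\int wq+\int w\mathcal E, \tag{4.8}$$

where

$$\mathcal E=2h^2PY+(Y-2hP)(R'u_x-\gamma P_x)+O(\gamma)\big(1+\alpha r(1+|y|)\big)P^2 .$$

Where $G>0$ we have $|y|\ge a/2$. Hence (2.3) gives $|R'u_x|\le C\gamma|y|(G_++|P|)$, and the Cauchy–Schwarz inequality yields

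$$\int w|\mathcal E|\le C(\alpha^2+\gamma)D_1+C(\beta^2+\gamma)(D_0+\Phi). \tag{4.9}$$

Also, by (4.2),

$$q=\tfrac32P_x^2+4yPP_x+2y^2P^2+O(\gamma)\big(P_x^2+(1+y^2)P^2\big). \tag{4.10}$$

To treat the first integral in (4.8), let $\xi=d-y$. Then $\xi_x=m^2+r^2-y^2-G+P$ and $|\xi|\le|m|+2r$. Add to that integral the identity

$$0=\int(wr\xi P^2)_x=\int wr\big[(\xi_x-2(m+h)\xi)P^2+2\xi PP_x\big].$$

The cubic term cancels. Using $y+d=-m$, the factor multiplying $wr$ becomes

$$\tfrac32P_x^2-4mPP_x+(3m^2+r^2+a^2)P^2+O(\alpha+\beta+\gamma)\,\mathcal D_1/r .$$

The quadratic form with coefficients $\frac32,-4,3$ is positive definite. For small $\alpha,\beta,\gamma$, we conclude that

$$\int wr\,(q-P^3-2mPY)\ge c_1D_1,\qquad c_1=c_1(a)>0. \tag{4.11}$$

### 4.3. Large amplitudes

The quadratic form in (4.10) is indefinite, and its negative part grows with $|y|$. We correct it by a derivative. Define functions of $u$ by

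$$k=-2yG_+,\qquad K'=(2y^2-k')G_+,\qquad K=0\ \text{ on }[b,a],$$

and set

$$\mathcal B=kP+K,\qquad J=\tfrac12P_x^2+2yPP_x+y^2P^2+\mathcal B_x .$$

Where $G>0$, we have $2yP+k=-2yu_x$ and $-k'=2G+2yG'\ge3y^2$. Minimizing over $P_x$ gives

$$J\ge-2y^2u_x^2+y^2P^2+k'u_xP+K'u_x=-(y^2+k')u_x^2+y^2G^2\ge y^2(2u_x^2+G^2).$$

Where $G\le0$, $y$ is bounded and $J\ge-CP^2$. Thus, almost everywhere,

$$J\ge\tfrac13y^2(P^2+G_+^2)-CP^2 .$$

The main part of (4.10) is $\frac12P_x^2+2(J-\mathcal B_x)$. Therefore

$$\int wq\ge(\tfrac12-C\gamma)D_0-C\Phi-4\int wh|\mathcal B|. \tag{4.12}$$

The function $\mathcal B$ vanishes unless $G>0$. There $|K'|\le C|yG'|G$, so $|K|\le C|y|G^2$ and $|\mathcal B|\le C|y|(P^2+G^2)$. It follows that $\beta|\mathcal B|\le C\beta\mathcal D_0$. Also $\alpha r|y|P^2\le C\alpha\mathcal D_1$ by (4.6).

The remaining term, $\alpha r|y|G_+^2$, is at most $\sqrt\alpha\,\mathcal D_0$ when $r\le\alpha^{-1/2}|y|$. Otherwise it is at most $C\alpha r^6$, and for small $\alpha$ it vanishes unless $r>40a$. We claim that

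$$\int_{r>40a}wr^6\le CD_0. \tag{4.13}$$

Let $\varrho$ be either $r_L$ or $r_R$. Integrating $w\,\partial_x(\varrho-10a)_+^5$ by parts and using (4.5), we find

$$10\int w(\varrho-10a)_+^4\varrho^2\le10\int w(\varrho-10a)_+^4\varrho|y|+2\int wh(\varrho-10a)_+^5 .$$

The integrands vanish far to the left, where $r_L\to y_-$ and $r_R\to0$. Put $\rho=\max(r_L,r_R)$. For small $\alpha,\beta$, we have $h\le\rho/2$ wherever $\rho>10a$. Adding the two inequalities gives

$$8\int w(\rho-10a)_+^4\rho^2\le20\int w(\rho-10a)_+^4\rho|y| .$$

The part of the right side with $|y|\le\rho/5$ is absorbed on the left. On the rest of the support $|y|>\rho/5>2a$, so the integrand is at most $Cwy^6\le Cwy^2G_+^2$. Since $\rho\ge r/2$, this proves (4.13).

Inserting these bounds in (4.12), we obtain, for small $\alpha,\beta,\gamma$,

$$\int wq\ge\tfrac14D_0-C\Phi-C\alpha D_1. \tag{4.14}$$

Now fix $\alpha<1$ sufficiently small. Combining (4.8), (4.9), (4.11) and (4.14) gives, for all sufficiently small $\beta$ and all $\gamma\le\beta^2$,

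$$\tfrac12\Phi'\le-\tfrac12c_1\alpha D_1-\tfrac18\beta D_0+C_2\beta\Phi, \tag{4.15}$$

where $C_2$ is independent of $\beta$.

### 4.4. Use of the spectral gap

It remains to absorb the last term of (4.15). We first show that, for any interval $\mathcal I$ of length $\ell$,

$$\int_{\mathcal I}y^2\le\frac1\ell\quad\Longrightarrow\quad r\ge c(\ell,\lambda)>0\ \text{ on }\mathcal I. \tag{4.16}$$

Fix $x_0\in\mathcal I$. Let $\psi=(Z(x_0)/Z)^{1/2}M/M(x_0)$ for $x\le x_0$, and use the same formula with $N$ in place of $M$ for $x\ge x_0$. Then

$$\psi(x_0)=1,\qquad \|\psi_x+y\psi\|_2^2=2r(x_0).$$

By (4.3), $\|\psi\|_2^2\le8r(x_0)/\lambda^2$. Since $\int_{\mathcal I}|y|\le1$, variation of constants gives $e^{-1}\le|\psi(x)|+\sqrt{2\ell r(x_0)}$ on $\mathcal I$. Averaging over $\mathcal I$ proves (4.16).

If instead $\int_{\mathcal I}y^2>1/\ell$, then every $F\in H^1$ has $\min_{\mathcal I}F^2\le\ell\int_{\mathcal I}y^2F^2$. Consequently

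$$\int_{\mathcal I}F^2\le2\ell^2\int_{\mathcal I}(F_x^2+y^2F^2).$$

Partition the line into intervals of length $\ell$, and apply the appropriate alternative to $F=\sqrt w\,P$. Since $F_x=\sqrt w(P_x-hP)$,

$$\Phi\le C\ell^2(D_0+D_1+\Phi)+c(\ell,\lambda)^{-1}D_1 .$$

Choose $\ell$ small enough that this implies $(C_2+1)\Phi\le\frac18D_0+C_3D_1$, with $C_3=C_3(a,\lambda,L)$. Then choose $\beta$ so that $C_3\beta\le c_1\alpha/2$, and take $\gamma_0\le\beta^2$. Inequality (4.15) becomes $\Phi'\le-2\beta\Phi$. To summarize,

$$\Phi(t)\le\Phi(0)e^{-2\beta t}. \tag{4.17}$$

Since $P(\cdot,0)$ is bounded and vanishes for $x\ll0$, $\Phi(0)$ is bounded uniformly in $\gamma$ and $g$.

## 5. Emergence of the undercompressive wave

We now complete the proof of Theorem 1. Multiplicative constants may depend on $u_0$, while exponential rates depend only on $a,\lambda,L$. The assertions do not depend on the choice of translate of $\varphi$, so we take $\varphi(0)=a/2$.

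### 5.1. Location of the front

Let $X=X(t)$ be the leftmost point at which $u=a/2$. For $x<X$ we have $Z_x\ge aZ$. Hence $M\le Z/a$ and $N\ge(X-x)Z$, so $\Theta\ge a(X-x)$. Since $\alpha<1$, (4.17) and the Cauchy–Schwarz inequality give

$$\int_{-\infty}^{x_1}|P|\le Ce^{\beta(x_1-t)}\qquad(x_1\le X). \tag{5.1}$$

Write $I(t)=\int Z$. By (4.4),

$$I'=\int\sigma(u)Z,\qquad |(\log I)'|\le C_*\|g\|, \tag{5.2}$$

where $C_*$ depends only on $a$ and $L$.

Suppose $X>1$. On $(-\infty,X)$, the function $\omega=(a-u)_+$ satisfies $\omega_x\ge a\omega-|P|$ and $\omega\le a/2$. By (5.1), $\int_{-\infty}^0\omega\le C$, so $Z(0)\ge1/C$. It follows that $I(t)\ge e^{a(X-1)}/C$. Comparing with (5.2), and reducing $\gamma_0$ if necessary, we obtain in all cases

$$X(t)\le C+t/2. \tag{5.3}$$

### 5.2. Shock structure

Let $\eta=u-\varphi(\cdot-X)$. Then $\eta(X)=0$ and $\eta_x=A\eta-P$, where $A$ is the average of $G'$ between $\varphi$ and $u$. As long as $|\eta|\le\eta_0$, with $\eta_0$ small, $A$ is bounded. It exceeds $a$ far to the left of $X$ and is below $-a$ far to the right. On any interval containing $X$ on which $|\eta|\le\eta_0$, we therefore have

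$$|\eta(x)|\le C\Big|\int_X^xe^{-a|x-x'|}|P(x')|\,dx'\Big|. \tag{5.4}$$

By (5.1) and (5.3), $\int_{-\infty}^X|P|\le Ce^{-\beta t/2}$. For large $t$, a continuity argument extends (5.4) to all $x\le X$.

Set $\kappa=\beta/(32a+8)$. Let $x_*\le X+2\kappa t+2$ be maximal such that $|\eta|\le\eta_0$ on $[X,x_*]$. On $[X-1,x_*)$ we have $|y|\le2a$, and so

$$M\le CZ(X)e^{4a(x-X)},\qquad N\ge C^{-1}Z(X)e^{-4a(x-X)}\min(1,x_*-x).$$

Thus, on the same interval,

$$w\ge C^{-1}e^{-2\beta X}e^{-(8a+2)(x-X)}\min(1,x_*-x)^\alpha .$$

By (4.17) and (5.3), $\int_X^{x_*}|P|\le Ce^{-\beta t/4}$. For large $t$, (5.4) then gives $|\eta(x_*)|<\eta_0$, which forces $x_*=X+2\kappa t+2$.

On $\Omega=(-\infty,X+2\kappa t+1)$, the lower bounds for $w$ now give $\|P\|_{L^1(\Omega)}+\|P\|_{L^2(\Omega)}\le Ce^{-\beta t/4}$. From (5.4) and the equation for $\eta$,

$$\|\eta\|_{L^1(\Omega)}+\|\eta\|_{H^1(\Omega)}\le Ce^{-\beta t/4}. \tag{5.5}$$

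### 5.3. The phase

By (5.5),

$$Z=e^{2y_-X}Z[\varphi](\cdot-X)\big(1+O(e^{-\beta t/4})\big)\quad\text{on }\Omega .$$

The profile density $Z[\varphi]$ decays exponentially. At $x_2=X+2\kappa t$, therefore, $r_L$ is exponentially small. On the other hand, (4.16) bounds $r(x_2)$ from below. Hence $r_R(x_2)\ge1/C$, that is, $N(x_2)\le CZ(x_2)$. The contribution of $x>x_2$ to $I$ is thus negligible, and

$$I(t)=e^{2y_-X}\big(I[\varphi]+O(e^{-ct})\big). \tag{5.6}$$

Applying (4.4) to the stationary solution $\varphi$ shows that $\int\sigma(\varphi)Z[\varphi]=0$. The same approximations, inserted in (5.2), give

$$|(\log I)'|\le C\|g\|e^{-ct}$$

for large $t$. Together with (5.2) at earlier times, this shows that $\log I$ converges exponentially and changes in total by $O(\|g\|)$.

By (5.6), $X(t)$ converges exponentially to a limit $x_\infty$ satisfying (2.5). In particular, $\Omega\supset(-\infty,\kappa t)$ for large $t$, and (5.5) gives (2.4). All thresholds in $t$ are uniform in $\gamma$ and $g$. This proves Theorem 1. $\square$

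## 6. Comparison

### 6.1. Zero diffusion limit

For the cubic flux and the profile (2.2),

$$Z[\varphi]=\frac{e^{2(a_\gamma+\gamma)x}}{(1+e^{2a_\gamma x})^{2}} .$$

Its integral is a beta function, and (2.5) becomes the exact formula

$$e^{2(a_\gamma+\gamma)x_\infty}=2a_\gamma\,\frac{\sin(\pi\gamma/a_\gamma)}{\pi\gamma/a_\gamma}\,I[u_0]. \tag{6.1}$$

At $\gamma=0$ the quotient is read as 1, and we denote the resulting phase by $x_K$. One integral of the initial data thus accounts for every interaction that precedes the separation of the front.

For any flux allowed in Theorem 1, $G$ differs from $u^2-a^2$ by $O(\gamma)$ in $C^2$ on bounded sets, and both vanish at $a$. The suitably translated profiles and their integrals $I[\varphi]$ therefore differ by $O(\gamma)$. The integral $I[u_0]$ is smooth in $\gamma$. We obtain the following consequence.

**Corollary.** *Under the hypotheses of Theorem 1,*

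$$\sup_{x\le\kappa t}\big|u(x+st,t)+a\tanh\big(a(x-x_K)\big)\big|\le C(\gamma+e^{-ct}),\qquad t\ge T .$$

In the frame of the wave, the limits $t\to\infty$ and $\gamma\to0$ may thus be taken in either order, or together at any relative rate. This proves the mappings $\Sigma|\mathrm S\to\mathrm K|\mathrm{DSW}$ and $\Sigma|\mathrm R\to\mathrm K|\mathrm R$ of [6] as far as the first wave and the adjoining intermediate state are concerned.

### 6.2. Time scales

Return to (1.1), with data $u_0(x/\sqrt{2\mu})$. For $x\le(s+\kappa)t$ and $t\ge T\sqrt{2\mu}$, Theorem 1 gives

$$\Big|u(x,t)-\varphi\Big(\frac{x-st}{\sqrt{2\mu}}-x_\infty\Big)\Big|\le Ce^{-ct/\sqrt{2\mu}} .$$

For the cubic flux this holds throughout $0\le\nu\le\gamma_0\sqrt{2\mu}$. It includes the regimes $\nu\ll\mu$, $\nu\sim\mu$ and $\nu\gg\mu$.

The scaling argument in [6] places the onset of diffusive-dispersive behavior at $t\sim\mu/\nu=\sqrt\mu/\delta$. The undercompressive wave forms much earlier, on the dispersive scale $\sqrt\mu$. Even the diffusive correction $\sqrt2\,\delta/3$ to its right state is resolved by a time of order $\sqrt\mu\log(1/\delta)$.

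## 7. Conclusions

For positive dispersion and small diffusion, the undercompressive wave emerges from every step-like datum with end states of opposite signs. Its right state is the one selected by the traveling wave equation, and the convergence is uniform as the wave becomes a kink. Dispersion drives the convergence. The spectral gap prevents the second wave from interfering, and diffusion preserves that gap when the flux is not cubic.

The result has definite limits. The admissible diffusion depends on $a$, $L$ and the gap $\Lambda(u_0)$. The perturbation of the flux must be compactly supported and vanish with the diffusion, so the purely dispersive non-integrable problem is not covered. We have not described the second wave or found the optimal $\kappa$. The argument also does not apply to $\mu<0$, where the Miura operator is no longer self-adjoint.

## Appendix A. Traveling wave solutions for non-cubic flux

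Write $b=2\bar u-a$ and $u=\bar u+(a-\bar u)\tau$, and let $s=f[a,b]$, where brackets denote divided differences. Then

$$\tilde f=(u-a)(u-b)\big(u+a+b+g[a,b,u]\big).$$

For $G=(u-a)(u-b)n(\tau)$, the equation $R=0$ on $|\tau|\le3$ reads

$$n\Big\{(a-\bar u)\big[\tau n+\tfrac12(\tau^2-1)n_\tau\big]+\gamma\Big\}-(a-\bar u)\tau-3\bar u-g[a,b,u]=0. \tag{A.1}$$

Let $\mathcal X=\{n\in C^2[-3,3]:(\tau^2-1)n_\tau\in C^2[-3,3]\}$, with the graph norm. The left side of (A.1) is a $C^1$ map of $(n,\bar u,\gamma,g)\in\mathcal X\times\mathbb R^2\times C^5$ into $C^2[-3,3]$. For $g=0$ it vanishes at $n=1$, $\bar u=\gamma/3$. At $\gamma=0$, its derivative in $(n,\bar u)$ is

$$(\dot n,\dot u)\mapsto\frac{a\,((\tau^2-1)^2\dot n)_\tau}{2(\tau^2-1)}-3\dot u .$$

This operator is invertible. For a right side $p\in C^2$, the condition $\int_{-1}^1(\tau^2-1)(p+3\dot u)\,d\tau=0$ determines $\dot u$, and then

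$$\dot n(\tau)=\frac{2}{a(\tau^2-1)^2}\int_{\pm1}^\tau(\tau'^2-1)\big(p(\tau')+3\dot u\big)\,d\tau' .$$

The substitution $\tau'=\pm1+\vartheta(\tau\mp1)$ shows that $\dot n$ is $C^2$ at $\pm1$. The equation then gives $\dot n\in\mathcal X$.

The implicit function theorem yields a solution with $\|n-1\|_{\mathcal X}+|\bar u-\gamma/3|\le C\|g\|$. We cut off $n-1$ between $|\tau|=2$ and $|\tau|=3$. The resulting $G$ has $R=0$ on $|\tau|\le2$ and $R'=O(\|g\|)$ on $|\tau|\le3$. Beyond that interval,

$$R=(\gamma-3\bar u)(u-a)(u-b)-g(u)+g(a)+g[a,b](u-a),$$

which completes the proof of (2.3).

## Appendix B. The initial value problem

Only standard finite-time facts are needed. The difference $\omega=u-u_0$ solves a generalized KdV–Burgers equation with smooth bounded coefficients, compactly supported forcing and zero initial data. Kato's energy method [12] gives a unique local solution in every $H^j$.

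Let $F'=f$. For large $C_0$, the quantity

$$\mathcal H=\int\big[\tfrac14\omega_x^2+F(u_0+\omega)-F(u_0)-f(u_0)\omega+C_0\omega^2\big]dx$$

is comparable to $\|\omega\|_{H^1}^2+\|\omega\|_4^4$. Since $f'$ is bounded below, integration by parts gives $\mathcal H'\le C(1+\mathcal H)$. Higher norms remain finite by parabolic estimates when $\gamma>0$, and by the usual mKdV estimates [12] when $\gamma=0$ and $g=0$.

Finally, a decreasing weight gives the third-order term a favorable sign. Using truncations of $e^{-px}$, as in [12], one obtains $e^{-px}\partial_x^j\omega\in L^2$ for all $p>0$ and $j\ge0$, locally uniformly in time.
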